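\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\divg}{\mathrm{div}}
\newcommand{\V}{\mathrm{Vol}}
\newcommand{\Lie}{\mathscr{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sm}{\mathsf{m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Resolution of Einstein orbifolds\\ by Einstein manifolds of unbounded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

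\begin{document}
\maketitle

\begin{abstract}
In dimension four, noncollapsing Einstein manifolds of bounded diameter have bounded topology, and they cannot converge to a singular spherical or hyperbolic orbifold. We show that dimension five behaves differently.

For every sufficiently large binary dihedral group $\Gamma$, we construct closed simply connected Einstein $5$-manifolds which converge to $S^5/\Gamma$ and whose second Betti numbers tend to infinity. Thus the question of Cheeger and Naber on bounding $b_2$ has a negative answer already for Einstein $5$-manifolds. The hyperbolic orbifold $\mathbb H^5/(\Z\times\Gamma)$ is resolved in the same way, by Poincar\'e--Einstein manifolds with a fixed conformal infinity.

The blow-up limit is a periodic Ricci-flat $5$-manifold with Euclidean volume growth and infinite topological type. Its tangent cone at infinity splits off a line while the manifold does not, which answers a question of Huang and Ozuch.
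\end{abstract}

\section{Introduction}
A Riemannian metric $g$ is Einstein if $\Ric(g)=\mu g$ for a constant $\mu$. This paper concerns the singular spaces to which such metrics converge, and the amount of topology that can be lost in the limit.

\subsection{Noncollapsing limits of compact Einstein manifolds}
Consider closed Einstein manifolds $(M^m,g)$ with
\begin{equation}\label{class}
|\mu|\le m-1,\qquad \mathrm{diam}(M,g)\le D,\qquad \V(M,g)\ge v>0.
\end{equation}
If the energy $\int_M|\Rm|^{m/2}$ is also bounded, then all Gromov--Hausdorff limits are orbifolds with isolated singularities \cite{And,BKN}, and only finitely many diffeomorphism types occur \cite{AC}. Cheeger and Naber \cite{CN} proved that for $m=4$ the energy bound follows from \eqref{class}.

For $m\ge5$ it does not, and the singular set of a limit can have dimension $m-4$. In \cite[Section 9]{CN}, Cheeger and Naber note that by work of Hein and Naber one cannot expect a bound on $b_3$ when $m\geq6$. They ask whether $b_2$ is bounded for noncollapsing manifolds with bounded diameter and Ricci curvature.

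\subsection{Resolution of Einstein orbifolds}
We say that an Einstein orbifold \textbf{admits a resolution sequence} if it is a Gromov--Hausdorff limit of smooth Einstein manifolds of the same dimension. We impose no energy bound.

For isolated singularities there are strong obstructions, found by Biquard \cite{Biq}, Morteza--Viaclovsky \cite{MV} and Ozuch \cite{Ozu1,Ozu2}. Huang and Ozuch \cite{HO} proved that no singular compact spherical or hyperbolic $4$-orbifold admits a resolution sequence. Yao \cite{Yao} obtained an obstruction in every dimension, assuming $\mu<0$, bounded energy and a smooth blow-up limit. Ozuch \cite{Ozu2} asked whether such obstructions exist along singular sets of codimension four in higher dimensions, and Huang and Ozuch raised the question for spherical orbifolds.

Let $\Gamma\subset \mathrm{SU}(2)$ act on the unit sphere $S^5\subset\C^2\oplus\R^2$. The quotient is singular along a circle. Our main theorem is the following.

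\begin{theorem}\label{main}
Let $\Gamma$ be a binary dihedral group of sufficiently large order. There are closed simply connected smooth $5$-manifolds $(M_j,g_j)$ such that
\begin{itemize}
\item $\Ric(g_j)=4g_j$;
\item $(M_j,g_j)\to S^5/\Gamma$ in the Gromov--Hausdorff sense, and smoothly away from the singular circle;
\item $b_2(M_j)\to\infty$.
\end{itemize}
\end{theorem}

Taking products with round spheres gives:

\begin{corollary}\label{cor}
Let $m=5$ or $m\ge7$. For suitable $D$ and $v$, the closed simply connected Einstein $m$-manifolds satisfying \eqref{class} have unbounded second Betti number. In particular they have infinitely many homotopy types.
\end{corollary}

Huang and Ozuch \cite{HO} also ask whether a complete Ricci-flat $5$-manifold can fail to split off a line when its tangent cone at infinity does. The blow-up limit of our sequence is such a manifold.

\begin{theorem}\label{flat}
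For the same groups $\Gamma$, there is a complete Ricci-flat $5$-manifold with Euclidean volume growth, a free isometric $\Z$-action, and $b_2=\infty$. Its tangent cone at infinity is $\R\times\R^4/\Gamma$, and it does not split off a line.
\end{theorem}

By \cite{CN}, five is the lowest dimension in which Corollary \ref{cor} can hold, and the lowest in which a Ricci-flat manifold with Euclidean volume growth can have infinite topological type. The construction also works for $\mu<0$.

\begin{theorem}\label{hyp}
For the same groups $\Gamma$ and every $l>0$, the product $(\R/l\Z)\times S^3/\Gamma$ is the conformal infinity of smooth Poincar\'e--Einstein $5$-manifolds $(M_j,g_j)$ with $b_2(M_j)\to\infty$. They converge to the hyperbolic orbifold $\mathbb H^5/(\Z\times\Gamma)$ in the pointed Gromov--Hausdorff sense.
\end{theorem}

\begin{remark}
The proof uses the symmetry of the orbifold along its singular circle, and it uses that $|\Gamma|$ is large. It does not treat closed hyperbolic orbifolds, small groups such as $\Z_2$, or the case $m=6$ of Corollary \ref{cor}.
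\end{remark}

We compare these results with earlier examples. B\"ohm's noncollapsing sequences \cite{Boh} live on fixed manifolds. So do the Sasaki--Einstein metrics over K\"ahler--Einstein cubic surfaces degenerating to $\mathbb{CP}^2/\Z_3$ \cite{OSS}, which resolve another spherical $5$-orbifold. Ozuch's positive Einstein $4$-manifolds of unbounded topology \cite{Ozu3} collapse. The Ricci-flat manifolds of infinite type in \cite{AKL,KRWY} have less than Euclidean volume growth.

The idea is as follows. The obstruction in \cite{Ozu2,Yao} comes from the freedom to rescale the blow-up limit. We build a blow-up limit whose size is held in equilibrium by two opposing effects. Start with a Gibbons--Hawking space whose poles lie on a large ring. At the centre insert the Atiyah--Hitchin manifold with the \emph{wrong orientation}. This is obstructed, and the obstruction has a definite sign because the Atiyah--Hitchin mass is negative. Now let the ring turn as one moves along a fifth coordinate $z$. This gives an obstruction of the opposite sign, and the two cancel at a suitable angular velocity. The negative mass also creates a short closed geodesic on the axis of the ring. Once in each period of $z$ we replace a neighbourhood of that geodesic by a Riemannian Schwarzschild metric, which raises $b_2$ by one.

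Several ingredients come from earlier work. Gluing Atiyah--Hitchin into Gibbons--Hawking with the hyperk\"ahler orientation is due to Sen \cite{Sen}, Foscolo \cite{Fos} and Schroers--Singer \cite{SS}. Slowly moving poles were studied by Ruback \cite{Rub}, and black hole metrics were used for surgery by Anderson \cite{And2}. The scaling deformation, and the use of the Bianchi identity to study its obstruction, come from Biquard--Hein \cite{BH} and Ozuch \cite{Ozu2}. The periodic model plays the role of Scherk's surface in Kapouleas's desingularizations \cite{Kap}.

\subsection{Outline of the paper}
\begin{itemize}
\item In Section 2 we construct approximate Einstein metrics depending on two real parameters: the angular velocity $\omega$ and the height $a$ of the surgery.
\item In Section 3 we determine the infinitesimal Einstein deformations of the model spaces.
\item In Section 4 we prove a uniform linear estimate and solve the Einstein equation in Bianchi gauge, modulo two obstructions $\lambda_1,\lambda_2$.
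\item In Section 5 we compute the obstructions, choose $(\omega,a)$ to make them vanish, and prove the theorems.
\end{itemize}

\subsection{Index of notations}
\begin{itemize}
\item $n$: a large even integer, with $|\Gamma|=2(n+4)$. Constants $c,C>0$ are independent of $n$ and of the parameters $j,\omega,a$, and $o(1)$ refers to $n\to\infty$.
\item $A\asymp B$ means $cB\le A\le CB$, and $A\lesssim B$ means $A\le C(\log n)^CB$.
\item $\varrho,\rho$: length scales, defined in Sections 2.1 and 2.3. For a tensor field, $t=O(\phi)$ includes derivatives, each of which gains one inverse power of the length scale of the space in question.
\item $\chi$: a cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\item $\delta_g=-\divg_g$, with adjoint $\delta_g^*$; $B_g=\delta_g+\frac12d\,\tr_g$; $\Delta=-\nabla^*\nabla$.
\item $P_g=\frac12\nabla^*\nabla-\mathring R$ on symmetric $2$-tensors, and $P_g=\frac12(\nabla^*\nabla-\mu)$ on $1$-forms. At a Ricci-flat metric, $d\Ric=P-\delta^*B$.
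\item $w$, $\|\cdot\|$, $\|\cdot\|_*$: the weight and the norms of Section 2.3. The seminorms $[\cdot]$, $[\cdot]_*$ are defined in Section 4.1.
\end{itemize}

\section{Preliminaries and Set-up}
\subsection{A Gibbons--Hawking orbifold}
For $x\in\R^3$ write $r=|x|$, and put
\[
p_k=\frac n2\Big(\cos\frac{2\pi k}{n},\sin\frac{2\pi k}{n},0\Big),\qquad
V_0=\sum_{k=0}^{n-1}\frac1{2|x-p_k|},\qquad V=V_0+\frac2r.
\]
Over the complement of the poles take the circle bundle with connection $\theta$ such that $d\theta=*dV$. Its fibre coordinate $\tau$ has period $2\pi$. Adding one point over each pole gives the Gibbons--Hawking orbifold
\[
(Z,\gamma),\qquad \gamma=V\,dx^2+V^{-1}\theta^2 .
\]
It is hyperk\"ahler, with K\"ahler forms $dx_i\wedge\theta+V{*dx_i}$ and complex structures $I_i$. It is smooth at the points over the $p_k$, which we call nuts, and has a $\Z_4$ singularity over $0$.

Let $d$ be the Euclidean distance to the nearest pole. We call $\cR=\{n/4\le r\le n\}$ the \textbf{ring region}. There
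\begin{equation}\label{ringV}
V\ge c\log\frac n{1+d},\qquad |\nabla V|\le C(d^{-1}+d^{-2}).
\end{equation}
For $r\le n/4$, Taylor expansion gives
\begin{equation}\label{taylor}
\begin{aligned}
V_0&=1+n^{-2}(x_1^2+x_2^2-2x_3^2)+O(r^4/n^4),\\
2\sum_k|x-p_k|&=n^2+x_1^2+x_2^2+2x_3^2+O(r^4/n^2).
\end{aligned}
\end{equation}
Let $c_n=\sum_{k\ne0}(2|p_k-p_0|)^{-1}\asymp\log n$. In the coordinate $\tilde x=c_n(x-p_0)$, the metric $c_n\gamma$ converges to the Taub--NUT metric with potential $1+1/(2|\tilde x|)$.

On $\{r\ge1\}$ we use the length scale
\[
\varrho=V^{1/2}d+(\log n)^{-1/2}.
\]
Thus $\varrho\asymp r$ for $r\le n/4$ and $\varrho\asymp\sqrt{nr}$ for $r\ge n$. After unwinding the fibre, $\gamma$ has uniformly bounded geometry at scale $\varrho$. Near the nuts this follows from the Taub--NUT limit. Elsewhere it follows from the estimates for the positive harmonic function $V$ on a ball of radius $d$. On $\cR$ we have
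\begin{equation}\label{ringint}
V\varrho^{-2}\lesssim\frac1{d(1+d)},\qquad \int_{\cR}\varrho^{-2}\,d\V_\gamma\lesssim n .
\end{equation}

Define
\[
u=2\sum_k|x-p_k|+8r,\qquad X=\nabla u,\qquad Y=\tfrac12I_3X,
\]
\[
o=\nabla^2u-2\gamma,\qquad K=\tfrac12\Lie_Y\gamma,\qquad\kappa=\int_Z|K|^2 .
\]
The tensors $o$ and $K$ describe the dilation and the rotation of the ring.

On $\{r\ge n\}$ let $V_\infty=(n+4)/(2r)$. The dipole term of $V$ vanishes, so $V-V_\infty=O(n^3/r^3)$. Subtract from $\theta$ the primitive of $*d(V-V_\infty)$ obtained by radial integration from infinity. The resulting connection and $V_\infty$ define the flat metric $\gamma_\infty$ of $\C^2/\Z_{n+4}$. Let $\zeta$ be a linear $I_3$-holomorphic coordinate, with $|\zeta|^2=2(n+4)r$, and let $Y_\infty=i\zeta$. Then
\begin{equation}\label{infty}
\gamma-\gamma_\infty,\qquad \varrho^{-2}(u-|\zeta|^2),\qquad \varrho^{-1}(Y-Y_\infty)\qquad\text{are }O\big((n/\varrho)^4\big).
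\end{equation}

Put $\sm=1$ on $\{1\le r<n/4\}$, $\sm=n/\varrho$ on $\cR$, and $\sm=(n/\varrho)^4$ on $\{r>n\}$.

\begin{lemma}\label{GH}
\begin{itemize}
\item[(1)] $\Delta u=8$ and $\divg Y=0$. The tensors $o$ and $K$ are trace-free and divergence-free, and $P_\gamma o=0$.
\item[(2)] $o,K=O(\sm)$. Also $X,Y=O(\varrho\sm)$ for $1\le r\le n$.
\item[(3)] If $r\to\infty$ and $r/n\to0$, then at scale $r$ the tensor $o$ converges to $o_0=2(dx_3^2-\theta^2)$.
\item[(4)] In the Taub--NUT limit at $p_0$, $c_no/n\to(4/\pi)\nabla^2\tilde x_1$.
\item[(5)] $cn^3\le\kappa\lesssim n^3$.
\end{itemize}
\end{lemma}
\begin{proof}
On functions of $x$ we have $\Delta_\gamma=V^{-1}\Delta_{\R^3}$, so $\Delta u=8$. Since $\gamma$ is Ricci-flat and $I_3$ is parallel, $X$ and $Y$ are harmonic vector fields, and $\divg Y=\frac12\tr(I_3\nabla^2u)=0$. Also $2P_\gamma\nabla^2u=-\nabla^2\Delta u$. This proves (1).

We have $|X|\le CnV^{-1/2}$ everywhere, and $|X|\le Cr$ for $1\le r\le n/4$ by \eqref{taylor}. Interior estimates and \eqref{infty} give (2), and \eqref{taylor} gives (3).

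The function $u-2|x-p_0|$ has Euclidean gradient $(4/\pi+o(1))ne_1$ at $p_0$, and Hessian at most $C\log n$ nearby. So $c_n(u-u(p_0))/n\to(4/\pi)\tilde x_1$. The convergence is smooth by elliptic regularity, which proves (4).

The upper bound in (5) follows from (2) and \eqref{ringint}. The tensor $K$ is the symmetric part of $\frac12I_3o$, and that of $I_3o_0$ is nonzero. So $|K|\ge c$ on $\{\varepsilon n\le r\le2\varepsilon n\}$ for a small fixed $\varepsilon$, which gives the lower bound.
\end{proof}

\subsection{Gluing construction}
\subsubsection{The Atiyah--Hitchin piece}
The Atiyah--Hitchin manifold $(AH,g_{AH})$ is complete and hyperk\"ahler, with an isometric $\mathrm{SO}(3)$-action. Its end is the quotient of the degree $4$ circle bundle over $\{r\ge r_0\}\subset\R^3$ by an involution $\iota$, which covers $x\mapsto-x$ and reverses the fibres. There, equivariantly,
\[
g_{AH}=\Big(1-\frac2r\Big)dx^2+\Big(1-\frac2r\Big)^{-1}\theta_0^2+O(e^{-cr}).
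\]
The fibre generates $\pi_1(AH)=\Z_2$. For these facts see \cite{AH,GM,Fos}.

The formula does not see the sign of $\theta_0$, and we choose $d\theta_0=+{*d}(2/r)$. This is the reversal of orientation. Over $\{r_0\le r\le n/4\}$ we can then identify this bundle with that of $Z$, so that $\theta=\theta_0+\alpha$. Here $\alpha=O(r^2/n^2)$ is the radial primitive of $*dV_0$.

Let $D_n\subset\mathrm{SO}(3)$ be generated by the rotation by $2\pi/n$ about the $x_3$-axis and by the \textbf{flip}, the rotation by $\pi$ about the $x_1$-axis. The form $\alpha$ is $D_n$-invariant and odd under $\iota$. The base is simply connected, so by parallel transport the actions of $D_n$ and $\iota$ extend uniquely to isometries of $Z$. The flip reverses $Y$. The other generator and $\iota$ preserve $Y$.

Let $N$ be the smooth $4$-manifold obtained by attaching the compact part of $AH$ to $(Z\cap\{r\ge r_0\})/\iota$. Since $\iota$ preserves the K\"ahler forms and reverses the circle action, the end of $N$ is that of $\C^2/\Gamma$, with $\Gamma$ binary dihedral of order $2(n+4)$. Every large binary dihedral group occurs in this way. Outside the compact part of $AH$ we always compute on the double cover.

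Put $U=V-\frac4r\chi(20r/n)$, so that $U=V_0-2/r$ for $r\le n/20$ and $U=V$ for $r\ge n/10$. Define
\[
\gamma_N=\begin{cases}
g_{AH},& r\le n^{0.1},\\
U\,dx^2+U^{-1}\theta^2,& 2n^{0.1}\le r\le n^{1.8},\\
\gamma_\infty,& r\ge2n^{1.8},
\end{cases}
\]
interpolating with $\chi$ in the two gaps. Likewise let $Y_N$ equal $0$ on the compact part of $AH$, equal $Y$ for $2r_0\le r\le n^{1.8}$, and equal $Y_\infty$ for $r\ge2n^{1.8}$.

\subsubsection{Rotation}
The parameters are an integer $j\ge n^{20}$ and real numbers
\begin{equation}\label{param}
\frac{2\pi}{\sqrt\kappa}\le\omega\le\frac{8\pi}{\sqrt\kappa},\qquad n^{0.6}\le a\le n^{0.8}.
\end{equation}
By Lemma \ref{GH}, $\omega\le Cn^{-3/2}$. Put
\[
q=\lfloor\sqrt\kappa\,n^{-0.45}\rfloor,\qquad L=\frac{2\pi}{q\omega}\asymp n^{0.45},\qquad \Lambda=\frac j\omega,\qquad\mu=\frac4{\Lambda^2}.
\]
Let $z$ range over the circle of length $2\pi\Lambda=jqL$. On its product with $N$ define
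\[
g'=dz^2+\gamma_N(\,\cdot+\omega Y_Ndz,\ \cdot+\omega Y_Ndz).
\]
The slices $\{z=\mathrm{const}\}$ have unit normal $\nu=\partial_z-\omega Y_N$ and second fundamental form $-\omega K_N$, where $K_N=\frac12\Lie_{Y_N}\gamma_N$. The Gauss, Codazzi and Riccati equations give
\begin{equation}\label{gauss}
\begin{aligned}
\Ric(g')(\nu,\nu)&=-\omega^2\big(Y_N\tr K_N+|K_N|^2\big),\\
\Ric(g')(\nu,\cdot)|_{TN}&=\omega\big(\delta K_N+d\,\tr K_N\big),\\
\Ric(g')|_{TN}&=\Ric(\gamma_N)+\omega^2\big(2K_N^2-\Lie_{Y_N}K_N-(\tr K_N)K_N\big).
\end{aligned}
\end{equation}
Covariant tensors on $N$ are extended so as to annihilate $\nu$. We keep the name $\cR$ for the product of the ring region with the circle.

\subsubsection{The Schwarzschild pieces}
Consider the fibre over $x=ae_3$, $z=0$. Near it, $g'$ is $\tau$-invariant, of the form $\check g+\ell^2(d\tau+A)^2$ with $\ell=U^{-1/2}$. On $\{|x-ae_3|\le a/2\}$ the $k$-th coordinate derivatives of $g'$, for $k\geq1$, are bounded by
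\[
C_k(a^{-2}+an^{-2}+\omega)\,a^{1-k}\le C_kn^{-1.2}a^{1-k}.
\]
Choose normal coordinates $y\in\R^4$ for $\check g$, with axes along $x_1,x_2,x_3,z$, and the radial gauge for $A$. Write $s=|y|$, $\ell_0=\ell(0)=1+o(1)$ and $g_E=dy^2+\ell_0^2d\tau^2$. By symmetry $d\ell(0)=b\,dy_3$ for a number $b$. For $s\le L/2$,
\begin{equation}\label{k1}
g'-g_E=k_1+O(n^{-1.8}s^2),\qquad k_1=2\ell_0b\,y_3\,d\tau^2+2\ell_0^2A_1d\tau=O(n^{-1.2}s),
\end{equation}
where $A_1$ is the linear part of $A$. By \eqref{taylor},
\begin{equation}\label{b}
b=-(1+o(1))\,a^{-2}+(2+o(1))\,an^{-2}.
\end{equation}

The Riemannian Schwarzschild metric
\[
g_S=F^{-1}ds^2+\ell_0^2F\,d\tau^2+s^2g_{S^3},\qquad F=1-\ell_0^2/s^2,\qquad s\ge\ell_0,
\]
is smooth and Ricci-flat on $\R^2\times S^3$. Do surgery on the fibre, and on $\{s\le L/5\}$ replace $g'$ by
\[
g_E+\chi(10s/L)(g_S-g_E)+(1-\chi(s/3))(g'-g_E).
\]
Repeat this at each of the $jq$ points $z\in L\Z$.

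\subsubsection{The orbifold piece}
For $r\ge2n^{1.8}$ we have $g'=dz^2+|d\zeta'|^2$, where $\zeta'=e^{i\omega z}\zeta$. This coordinate is well defined because $\omega\Lambda$ is an integer. Let $\sigma=|\zeta'|$. On $\{n^2\le\sigma\le2n^2\}$ interpolate between $g'$ and the round metric of radius $\Lambda$,
\[
d\sigma^2+\Lambda^2\sin^2(\sigma/\Lambda)\,g_{S^3/\Gamma}+\cos^2(\sigma/\Lambda)\,dz^2,
\]
and use the round metric for $2n^2\le\sigma\le\pi\Lambda/2$. The result is a closed Riemannian $5$-manifold $(M,g_0)$.

Let $\cG$ be the finite group generated by the translation $z\mapsto z+L$, the rotation by $2\pi/n$, and the flip combined with $z\mapsto-z$. It preserves $g'$. The stabilizer of a surgery circle acts on $(y,\tau)$ through $\mathrm O(4)\times\mathrm O(2)$, and $\cG$ acts on the spherical part by isometries. So $\cG$ acts isometrically on $(M,g_0)$. \emph{All tensors on $M$ below are $\cG$-invariant, and all integrals are taken over one period $0\le z\le L$.}

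\subsection{Weighted H\"older norms on the glued manifold}
Extend $\varrho$ by $1$ on the compact part of $AH$ and by $\sigma$ on $\{\sigma\ge n^2\}$. Extend $s$ to $M$ as a function comparable to $1$ plus the distance to the nearest Schwarzschild sphere $\{s=\ell_0\}$. Put $\rho=\min(\varrho,s)$. By construction $\Rm(g_0)=O(\rho^{-2})$.

Fix $\beta=10^{-3}$ and define
\[
w=\begin{cases}(n/\rho)^{1/5}&\text{inside }\cR\ \ (r<n/4),\\ (n/\rho)^{\beta}&\text{on }\cR,\\ (n/\rho)^{3/2}&\text{outside }\cR\ \ (r>n).\end{cases}
\]
Both $\rho$ and $w$ vary by bounded factors on balls of radius $c\rho$. Let $|t|_{k;p}$ be the scale-invariant $C^{k,1/2}$ norm of $\exp_p^*t$ on the ball of radius $c\rho(p)$ in $T_pM$, and put
\[
\|t\|=\sup_p w(p)^{-1}|t|_{2;p},\qquad \|f\|_*=\sup_p\rho(p)^2w(p)^{-1}|f|_{0;p}.
\]
The Schauder estimates hold in these norms with uniform constants.

\begin{proposition}\label{error}
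The error $E=\Ric(g_0)-\mu g_0$ satisfies $\|E\|_*\le C/n$.
\end{proposition}
\begin{proof}
The spherical interpolation and the term $\mu g_0$ on $\{\sigma\le2n^2\}$ are negligible, since $\Lambda\ge n^{20}$.

\textbf{The term $\Ric(\gamma_N)$.} The two metrics interpolated at $r\asymp n^{0.1}$ differ by $O(n^{-1.8})$. For $n^{0.1}\le r\le n/20$, write locally $\theta_0=d\tau+\alpha_0$ with $\alpha_0=O(1/r)$. Consider the metrics of Gibbons--Hawking form with potential and connection
\[
1+t_1(V_0-1)-2t_2/r,\qquad d\tau+t_1\alpha+t_2\alpha_0 .
\]
They are Ricci-flat when $t_1t_2=0$. Integrating the mixed derivative in $(t_1,t_2)$ gives $r^2\Ric=O(r^2n^{-2}\cdot r^{-1})=O(1/n)$ at $t_1=t_2=1$. For $n/20\le r\le n/10$ we have $\gamma_N-\gamma=O(1/n)$. At $r\asymp n^{1.8}$ we have $\varrho\asymp n^{1.4}$, and the error in \eqref{infty} is $(n/\varrho)^4\asymp w/n$. Elsewhere $\Ric(\gamma_N)=0$.

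\textbf{The other terms of \eqref{gauss}.} For $r\le n/4$ we have $\gamma_N-\gamma=O(1/r)$ and $K_N-K=O(1/r)$. Since $K$ is trace-free and divergence-free, these terms are $\varrho^{-2}O(\omega+\omega^2r^2)$. On $\cR$ they are $\varrho^{-2}O(\omega^2n^2)$. For $r\ge n$ they are $\varrho^{-2}O(\omega^2\varrho^2\sm)$, with an additional $\varrho^{-2}O(\omega\varrho\sm)$ where $r\asymp n^{1.8}$. All of these are $O(\rho^{-2}w/n)$.

\textbf{The Schwarzschild pieces.} By \eqref{k1} and $g_S-g_E=O(s^{-2})$, the surgery changes $\Ric$ by $O(n^{-1.2}s^{-3})$, and by a further $O(L^{-4})$ where $s\asymp L$. In the latter region $w/n\asymp n^{-0.89}$, which exceeds $L^{-2}$.
\end{proof}

\section{Infinitesimal Einstein deformations}
\subsection{On hyperk\"ahler ALF spaces}
Let $B$ be a hyperk\"ahler $4$-manifold. Its trace-free symmetric $2$-tensors form the bundle $\Lambda^+\otimes\Lambda^-$, and $\Lambda^+$ has a parallel frame. In that frame $2P$ is the Hodge Laplacian on three copies of $\Lambda^-$; see \cite{Biq}. Hence a symmetric $2$-tensor or $1$-form $t$ on $\R\times B$ splits into functions, $1$-forms on $B$, and anti-self-dual $2$-forms $\varpi$. For compactly supported $t$,
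\begin{equation}\label{stable}
2\int\langle Pt,t\rangle=\int|\partial_zt|^2+|\cD t|^2 .
\end{equation}
Here $\cD t$ consists of the covariant derivatives along $B$ of the functions and $1$-forms, and of a fixed multiple of the forms $d\varpi$. For arbitrary $t$ and a cutoff $\phi$, it follows that
\begin{equation}\label{cacc}
\int|\partial_z(\phi t)|^2+|\cD(\phi t)|^2=\int2\phi^2\langle Pt,t\rangle+|\nabla\phi|^2|t|^2 .
\end{equation}

We use Hitchin's theorem \cite{Hit}: the space of $L^2$ harmonic $2$-forms is one-dimensional on Taub--NUT and on the double cover of $AH$. In the second case it is spanned by Sen's form, which is odd under the deck transformation. So $AH$ itself has none.

\begin{lemma}\label{ALF}
Let $B$ be Taub--NUT or $AH$. Suppose $Pt=0$ on $\R\times B$ and $|t|\le C(1+r)^{-\varepsilon}$ for some $\varepsilon>0$. If $B$ is Taub--NUT and $t$ is a symmetric $2$-tensor, then $t$ is a linear combination of the $\nabla^2\tilde x_i$. In the other cases $t=0$.
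\end{lemma}
\begin{proof}
Apply \eqref{cacc} to $t$, $\partial_zt$ and $\partial_z^2t$. Balls of radius $R$ have volume at most $CR^4$, so the integral of $|\partial_z^3t|^2$ over such a ball is at most $CR^{-2}$. Thus $\partial_z^3t=0$, and the bounded tensor $t$ is independent of $z$.

We may assume $\varepsilon<1$. On the end, $(\Delta+Cr^{-3})|t|\ge0$, and $r^{-p}$ is a strict supersolution of this operator for $0<p<1$. Comparison with $Cr^{-0.9}+\varepsilon'r^{-\varepsilon/2}$, with $\varepsilon'\to0$, gives $|t|\le Cr^{-0.9}$. Now \eqref{cacc} on $B$ gives $\cD t=0$. So the functions and $1$-forms vanish, and each $\varpi$ is closed.

The refined Kato inequality $|\nabla\varpi|^2\ge\frac32|\nabla|\varpi||^2$ of \cite{Sea} gives $(\Delta+Cr^{-3})|\varpi|^{1/2}\ge0$. The same comparison yields $|\varpi|\le Cr^{-1.8}$, so $\varpi\in L^2$. By Hitchin's theorem the space of solutions is zero on $AH$ and has dimension at most $3$ on Taub--NUT. The Hessians of the harmonic functions $\tilde x_i$ are three independent solutions, of size $O(r^{-2})$.
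\end{proof}

\subsection{On the Schwarzschild metric}
Scale so that $\ell_0=1$. The function $\psi_i=\varphi(s)y_i/s$ is harmonic when $(s^3F\varphi')'=3s\varphi$. The solution which is regular and positive at $s=1$ is increasing, so it grows linearly. We normalize it so that $\varphi=s-\frac1{4s}+O(s^{-2})$. Then $\nabla^2\psi_i=O(s^{-3})$ is trace-free, divergence-free and in $\ker P$, and
\begin{equation}\label{psi}
\nabla^2\psi_i(\partial_\tau,\partial_\tau)=s^{-4}y_i+O(s^{-4}),\qquad
\nabla^2\psi_i(\partial_s,\cdot)=\tfrac12s^{-3}dy_i+O(s^{-4}).
\end{equation}

The next lemma is a Riemannian counterpart of the mode stability in \cite{IK}. We give a direct proof. The negative direction used in it is the analogue of the one in \cite{GPY}.

\begin{lemma}\label{Sch}
If $P_{g_S}h=0$ and $|h|\le Cs^{-\varepsilon}$ for some $\varepsilon>0$, then $h$ is a linear combination of $\nabla^2\psi_1,\dots,\nabla^2\psi_4$.
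\end{lemma}
\begin{proof}
Comparison with powers of $s$, as above, gives $h=O(s^{-3/2})$. On all tensors with this decay consider
\[
\cQ(h)=\int|\nabla h|^2-2\langle\mathring Rh,h\rangle .
\]
We show that $\cQ$ is positive definite on a subspace of codimension $5$, and that it takes a negative value. Then $\dim\ker P\le4$, and the lemma follows from \eqref{psi}.

Let $g_1$ and $g_2$ be the parts of $g_S$ along $\R^2$ and $S^3$. The sectional curvature is $3s^{-4}$ along $\R^2$, $s^{-4}$ along $S^3$, and $-s^{-4}$ on mixed planes. Hence $s^4\mathring R$ has eigenvalue $5$ on the unit tensor $e=(3g_1-2g_2)/\sqrt{30}$, has eigenvalue $1$ on the mixed components, and is nonpositive on the remaining ones.

Write $h=\phi e+h_\perp$ with $h_\perp\perp e$. This splitting is parallel along $\R^2$. Let $e_0=\sqrt F\partial_s$, and let $e_1,e_2,e_3$ be orthonormal and tangent to $S^3$. Then
\[
s\nabla_{e_k}e=\tfrac5{\sqrt{30}}\sqrt F\,(e_k\otimes e_0+e_0\otimes e_k),\qquad
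s\langle\nabla_{e_k}h,e\rangle=\mathbf p_k-\sqrt F\,\mathbf q_k .
\]
Here $\mathbf p$ is the gradient of $\phi$ on the unit sphere, and $\mathbf q_k=\frac{10}{\sqrt{30}}h(e_k,e_0)$, so that $|\mathbf q|^2\le\frac53|h_\perp|^2$. We have
\[
|\mathbf p-\sqrt F\mathbf q|^2-(1-F)(|\mathbf p|^2-|\mathbf q|^2)=|\sqrt F\mathbf p-\mathbf q|^2\ge0 .
\]
Writing $\nabla'$ for the derivative along $\R^2$, we obtain
\begin{equation}\label{Qlow}
\cQ(h)\ge\int\Big(|\nabla'h_\perp|^2-\frac{11}{3s^4}|h_\perp|^2\Big)+\int\Big(|\nabla'\phi|^2+\frac{|\mathbf p|^2-10\phi^2}{s^4}\Big).
\end{equation}

For a decaying radial function $f$, the variable $\mathsf x=s^{-2}$ gives
\[
\frac{\int|e_0f|^2}{\int s^{-4}f^2}=\frac{\int_0^14(1-\mathsf x)f_{\mathsf x}^2\,d\mathsf x}{\int_0^1f^2\,\mathsf x^{-1}d\mathsf x}.
\]
The associated operator sends $\mathsf x^k$ to $4k^2\mathsf x^k-4k(k-1)\mathsf x^{k-1}$. Polynomials vanishing at $0$ are dense, so its eigenvalues are $4,16,\dots$, and the first eigenfunction is $s^{-2}$. Since $4>11/3$, Kato's inequality shows that the first integral in \eqref{Qlow} is positive definite.

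For the second integral, decompose $\phi$ into Fourier modes in $\tau$ and spherical harmonics.
\begin{itemize}
\item A nonzero Fourier mode gains at least $F^{-1}\phi^2\ge\frac{27}4s^{-4}\phi^2$, and $4+\frac{27}4>10$.
\item A spherical harmonic of degree at least $2$ gains $8s^{-4}\phi^2$, and $4+8>10$.
\item Five radial functions remain, belonging to the harmonics of degrees $0$ and $1$. If each is orthogonal to the first eigenfunction, we use $16>10$.
\end{itemize}
This gives the subspace of codimension $5$.

Finally $|\nabla e|^2=5F/s^2$ and $-\Delta s^{-7/2}=(-\frac{21}4s^{-2}+\frac{49}4s^{-4})s^{-7/2}$. Therefore
\[
\cQ(s^{-7/2}e)=-\int\big(\tfrac14s^{-2}+\tfrac{11}4s^{-4}\big)s^{-7}<0 .\qedhere
\]
\end{proof}

\subsection{On the compact orbifold}
\begin{lemma}\label{sphere}
Suppose $Pt=0$ on the unit sphere $S^5\setminus S^1$, with $\mu=4$, and $|t|\le C\sigma^{-3/2}$. A symmetric $2$-tensor $t$ then vanishes, and a $1$-form $t$ is Killing. No nonzero Killing field of $S^5/\Gamma$ is $\cG$-invariant.
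\end{lemma}
\begin{proof}
The circle has codimension $4$ and $3/2<2$, so the singularity is removable. The operator $2P$ equals $\nabla^*\nabla+2$ on trace-free tensors and $\nabla^*\nabla-8$ on traces. On $1$-forms it is the Hodge Laplacian minus $8$. The spectrum on functions is $0,5,12,\dots$, and the coclosed $1$-forms with eigenvalue $8$ are the Killing forms. This proves the first assertion.

Since $\Gamma$ is nonabelian, the Killing fields of $S^5/\Gamma$ are spanned by the rotation along the circle and the three fields $I_i\zeta'$. The flip reverses the first. On the other three, $D_n$ acts by its standard representation, which has no invariant vector.
\end{proof}

\subsection{Approximate deformations on the glued manifold}
Let $o_1$ be a positive multiple of $\chi(c_nd)\,o$ on $\cR$. Let $o_2$ be a positive multiple of $\chi(s/3)\nabla^2\psi_3$ on every Schwarzschild piece. Extend both by zero and normalize them by $\|o_i\|_*=1$. They are $\cG$-invariant, and $o_1$ is independent of $z$.

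\section{Detecting Einstein metrics in Bianchi gauge}
From now on $P=P_{g_0}$ and $n$ is sufficiently large. For $g=g_0+h$ put
\[
\Phi(h)=\Ric(g)-\mu g+\delta_g^*B_{g_0}h=E+Ph+Q(h).
\]
The remainder $Q(h)$ consists of a contraction of $E$ with $h$ and of terms at least quadratic in the $2$-jet of $h$.

\subsection{The linearized map}
Displacements of the ring which vary with $z$ give eigenvalues of $P$ of size $L^{-2}$. We control them with a separate seminorm. On $\cR$ the field $\partial_z$ is Killing. Let $\bar t$ be the average of $t$ under its flow, and let $t'=t-\bar t$. Choose a cutoff $\vartheta$, a fixed function of $r/n$, supported in the interior of $\cR$ and equal to $1$ on $\{3n/8\le r\le3n/4\}$. With $W=\vartheta^{10000}$ put
\[
[t]=n^{100}\sum_{k=0}^2\|W\nabla^kt'\|_{L^2},\qquad [f]_*=n^{100}\|Wf'\|_{L^2}.
\]

\begin{lemma}\label{osc}
For symmetric $2$-tensors and for $1$-forms, $[t]\le n^{0.91}[Pt]_*+\|t\|$.
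\end{lemma}
\begin{proof}
\textbf{Step 1: A Hardy inequality.} Let $b_0>0$ be the Newtonian potential on $\R^3$ of $V\varrho^{-2}1_{\cR}$. Then $-\Delta_\gamma b_0=\varrho^{-2}$ on $\cR$. Summing \eqref{ringint} over dyadic values of $d$ gives $b_0\lesssim1$. Hence, for functions $f$ compactly supported in $\cR$,
\begin{equation}\label{hardy}
\int\varrho^{-2}f^2\lesssim\int\frac{-\Delta_\gamma b_0}{b_0}f^2\le\int|\nabla f|_\gamma^2 .
\end{equation}

\textbf{Step 2: Coercivity.} Let $\phi$ be a tensor compactly supported in $\cR$ with $\bar\phi=0$. Split it as $\phi_++\phi_-$ according to parity under $\nu\mapsto-\nu$, and regard the components as $z$-dependent tensors on $Z$. Let $D$ be the connection of $\gamma$. Put $|\phi|_1=|D\phi|+|\phi|/\varrho$ and $v=\omega n\le Cn^{-1/2}$. Lemma \ref{GH} and the Gauss, Codazzi and Riccati equations give the following.
\begin{itemize}
\item Along the slices, $\nabla-D=O(v/\varrho)$, and this difference exchanges parities.
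\item $|\nabla_\nu\phi-\partial_z\phi|\le Cv|\phi|_1$.
\item The components of $\Rm(g_0)$ with exactly one entry $\nu$ are $O(v/\varrho^2)$ and exchange parities. The others differ from those of $dz^2+\gamma$ by $O(v^2/\varrho^2)$.
\end{itemize}
By \eqref{stable}, therefore,
\[
2\int\langle P\phi,\phi\rangle\ge\int|\cD\phi|^2+\tfrac12|\partial_z\phi|^2-Cv|\phi_+|_1|\phi_-|_1-Cv^2|\phi|_1^2 .
\]
The odd part is a $1$-form or a function on $Z$, so \eqref{hardy} gives $\int|\phi_-|_1^2\lesssim\int|\cD\phi|^2$. Since $\varrho^{-1}\lesssim1$, we also have $\int|\phi|_1^2\lesssim\int|\cD\phi|^2+|\phi|^2$. By Young's inequality the two negative terms are at most
\[
\tfrac12\int|\cD\phi|^2+Cn^{-1}(\log n)^C\int\big(|\cD\phi|^2+|\phi|^2\big).
\]
Now $\int|\partial_z\phi|^2\ge(2\pi/L)^2\int|\phi|^2$ and $L^{-2}\asymp n^{-0.9}$. So $\int\langle P\phi,\phi\rangle\ge cL^{-2}\int|\phi|^2$. Since $|\Rm|\lesssim1$, integration by parts then gives $\|\phi\|_{W^{2,2}}\lesssim L^2\|P\phi\|_{L^2}$.

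\textbf{Step 3: Localization.} Apply this to $\phi=Wt'$, and note that $P(t')=(Pt)'$. We have $|\nabla W|+|\nabla^2W|\le Cn^{-1}\vartheta^{9998}$. Separating the cases $\vartheta^2\ge n^{-0.05}$ and $\vartheta^2<n^{-0.05}$, this is at most $Cn^{-0.95}W+n^{-240}$. Hence
\[
[t]\lesssim L^2\big([Pt]_*+n^{-0.95}[t]+n^{-100}\|t\|\big).
\]
The middle term can be absorbed, and the lemma follows.
\end{proof}

\begin{proposition}\label{linear}
For every symmetric $2$-tensor $f$ there are unique $t$ and $\lambda\in\R^2$ with
\[
Pt=f+\lambda_1o_1+\lambda_2o_2,\qquad \int\langle t,o_1\rangle=\int\langle t,o_2\rangle=0 .
\]
They satisfy
\begin{equation}\label{est}
\|t\|+[t]+|\lambda|\le C\big(n^{3\beta}\|f\|_*+n^{0.91}[f]_*\big).
\end{equation}
The same estimate, with $\lambda=0$, holds for every $1$-form $t$ with $Pt=f$.
\end{proposition}
\begin{proof}
The problem has index zero, so it suffices to prove the estimate. By Lemma \ref{osc} it suffices to show that
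\[
\|t\|+|\lambda|\le C\big(n^{3\beta}\|f\|_*+n^{-1}[t]\big).
\]
If this fails, there is a sequence $n\to\infty$, with arbitrary admissible $j,\omega,a$, along which
\[
\|t\|+|\lambda|=1,\qquad n^{3\beta}\|f\|_*\to0,\qquad [t]\le n .
\]
We show that $\lambda\to0$ and $\sup|t|/w\to0$, which contradicts the Schauder estimate. We pass to subsequences freely.

On $\{\vartheta=1\}$ we have $\|t'\|_{L^2}\le n^{-99}$ and $|\nabla t'|\lesssim n^\beta$, and the inverse of the injectivity radius is $\lesssim1$. So $t'\to0$ uniformly on $\cR\cap\{d\le n/10\}$. All limits taken there are therefore independent of $z$.

\textbf{Step 1: The model spaces.} Normalize $t$ by the value of $w$ at a nut, on a Schwarzschild sphere, or at a point of the compact part of $AH$. After rescaling, it converges to a solution $t_\infty$ on the corresponding model which decays like a negative power of the radius. If $t$ is a $1$-form, or if the model is $\R\times AH$, then $t_\infty=0$ by Lemma \ref{ALF} or the maximum principle.

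On Taub--NUT, Lemma \ref{GH}(4) gives $Pt_\infty=c(\lim\lambda_1)\chi\nabla^2\tilde x_1$. Pairing with $\nabla^2\tilde x_1=O(r^{-2})$ and integrating by parts gives $\lim\lambda_1=0$. So $t_\infty$ is a combination of the $\nabla^2\tilde x_i$. Invariance under the flip excludes $i=2,3$, and orthogonality to $o_1$ excludes $i=1$.

On Schwarzschild, pairing with $\nabla^2\psi_3$ gives $\lim\lambda_2=0$ in the same way. By Lemma \ref{Sch}, $t_\infty$ is a combination of the $\nabla^2\psi_i$. The rotation by $\pi$ about the $x_3$-axis excludes $i=1,2$, the flip excludes $i=4$, and orthogonality to $o_2$ excludes $i=3$.

\textbf{Step 2: Near the ring.} Take points $x_n\in\cR$ with $d(x_n)\log n\to\infty$ and $d(x_n)/n\to0$. Rescale $\R^3$ about $x_n$ by $1/d(x_n)$. The nuts converge to a set $\Sigma$, which is a point, an arithmetic progression on a line, or a line. By \eqref{ringV}, $V/V(x_n)\to1$ away from $\Sigma$, and the fibres collapse. Thus the components of $t/w(x_n)$ in the coframe
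\begin{equation}\label{coframe}
V^{1/2}dx_i,\qquad V^{-1/2}\theta,\qquad dz
\end{equation}
converge to harmonic functions on $\R^3\setminus\Sigma$, bounded by $C\,\mathrm{dist}(\cdot,\Sigma)^{-\beta}$.

In the first two cases the singularities are removable, and Liouville's theorem shows that the limits vanish. In the third case the rotations in $\cG$ make the limits invariant along the line. A harmonic function on $\R^2\setminus\{0\}$ bounded by $C|x|^{-\beta}$ vanishes, by its Fourier expansion. With Step 1, we conclude that $|t|/w\to0$ along every sequence in $\cR$ with $d/n\to0$.

\textbf{Step 3: The scale of the ring.} Rescale $\R^3$ by $1/n$. Then $V$ converges to the potential $V_*$ of a uniform measure on a circle $\mathcal C$. The fibres and the period $L$ collapse. So the components of $t$ in the coframe \eqref{coframe} converge in $C^2_{loc}$ to functions on $\R^3\setminus(\mathcal C\cup\{0\})$. They are bounded by multiples of
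\begin{equation}\label{limitbounds}
\mathrm{dist}(\cdot,\mathcal C)^{-\beta}\ \text{ near }\mathcal C,\qquad |x|^{-1/5}\ \text{ near }0,\qquad|x|^{-3/4}\ \text{ near }\infty .
\end{equation}

Fix a small $\varepsilon$ and let $\phi=\chi(\varepsilon r/n)-\chi(r/(\varepsilon n))$. On the support of $\phi$, $g_0$ differs from the product $\bar g=dz^2+\gamma$ by $O(n^{-0.4})$. Also $\int w^2\rho^{-2}\lesssim n^{1+2\beta}L$ there, by \eqref{ringint}. We apply \eqref{cacc} for $\bar g$. The contributions of $f$ and of $g_0-\bar g$ are $o(nL)$. That of $\lambda_1o_1$ vanishes by orthogonality, up to the same error. Estimating the cutoff term by $|t|\le w$, we find
\[
\frac1{nL}\int|\cD(\phi t)|^2\le o(1)+C(\varepsilon^{3/5}+\varepsilon^{1/2}).
\]
Since $\varepsilon$ is arbitrary, $\cD t$ vanishes in the limit. The function and $1$-form components then have constant norm, so they vanish by \eqref{limitbounds}.

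Write an anti-self-dual component as $\varpi=\sum H_i(dx_i\wedge\theta-V{*dx_i})$, and put $H=\sum H_idx_i$. When $H$ is independent of $\tau$,
\[
d\varpi=dH\wedge\theta-V^{-1}\divg(V^2H)\,dx_1\wedge dx_2\wedge dx_3 .
\]
So the limit satisfies $dH=0$ and $\divg(V_*^2H)=0$. By \eqref{limitbounds}, $H$ has no period around $\mathcal C$. Hence $H=d\psi$, where $\psi$ is bounded near $\mathcal C\cup\{0\}$ and is at most $C|x|^{1/4}$ at infinity. The function $V_*\psi$ is harmonic and tends to $0$ at infinity. It follows that $\psi$ is bounded and $|d\psi|\le C|x|^{-2}$ there. Now integrate $\divg(V_*^2\psi\,d\psi)=V_*^2|H|^2$. Since $V_*$ is only logarithmically singular along $\mathcal C$, all boundary terms tend to zero. Thus $H=0$.

With Step 2, this shows that $|t|/w\to0$ uniformly on $\{n/A\le r\le An\}$ for each fixed $A$.

\textbf{Step 4: The inner neck.} Consider $\{A\le r\le n/A,\ s\ge A\}$. At scale $\rho$, the metric there differs from $dx^2+dz^2+d\tau^2$ by $O(1/A)+o(1)$. Put
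\[
s_\pm^2=|x\mp ae_3|^2+\Big(\frac L{2\pi}\Big)^2\sin^2\frac{\pi z}L,\qquad b_1=n^{1/5}\big(r^{-1/5}+s_+^{-1/5}+s_-^{-1/5}\big)\asymp w .
\]
In the flat metric $\Delta s_\pm^2\ge\frac{11}2$ and $|\nabla s_\pm|\le1$, so $\Delta s_\pm^{-1/5}\le-cs_\pm^{-11/5}$. Hence, for a large fixed $A$,
\[
(\Delta+C|\Rm|+|\mu|)\,b_1\le-c\rho^{-2}b_1,\qquad (\Delta+C|\Rm|+|\mu|)\,|t|\ge-2|f| .
\]
On the boundary $|t|/w\to0$, by Steps 1 and 3. The maximum principle for $|t|/b_1$ gives the same throughout the region.

\textbf{Step 5: The outer region.} Rescale by $\Lambda^{-1}$, divide $t$ by $(n/\Lambda)^{3/2}$, and lift to $S^5$. The limit satisfies the hypotheses of Lemma \ref{sphere}. An invariant $1$-form is orthogonal to all Killing fields on each level set of $\sigma$, and this passes to the limit. So the limit vanishes, and $|t|/w\to0$ on $\{\sigma\ge\Lambda/A\}$.

On $\{r\ge An,\ \sigma\le\Lambda/A\}$ the metric is close to that of $\R\times\R^4/\Gamma$ at scale $\sigma$. For the flat metric $\Delta\sigma^{-3/2}=-\frac34\sigma^{-7/2}$. The argument of Step 4 therefore applies with the barrier $(n/\sigma)^{3/2}\asymp w$.

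These regions cover $M$, and the proof is complete.
\end{proof}

\subsection{Einstein metrics modulo obstructions}
\begin{proposition}\label{solve}
There are a smooth $h$ and $\lambda\in\R^2$, depending continuously on $(\omega,a)$, such that
\begin{equation}\label{eq}
\Phi(h)=\lambda_1o_1+\lambda_2o_2,\qquad\|h\|+[h]\le n^{-0.99}.
\end{equation}
If $\lambda_2=0$, then the $1$-form $\xi=B_{g_0}h$ satisfies
\begin{equation}\label{gauge}
\|\xi\|\lesssim n^{3\beta}|\lambda_1| .
\end{equation}
In particular, if $\lambda=0$ then $g=g_0+h$ satisfies $\Ric(g)=\mu g$.
\end{proposition}
\begin{proof}
Let $h,k$ lie in the ball defined in \eqref{eq}. Since $w\lesssim n^{1/5}$,
\[
\|Q(h)-Q(k)\|_*\lesssim n^{-0.79}\|h-k\|.
\]
On $\cR$ the tensor $Q(\bar h)-Q(\bar k)$ is independent of $z$, and we have $w\lesssim n^\beta$ and $\rho^{-1}\lesssim1$. Write $|\cdot|_2$ for the pointwise norm of the $2$-jet. Taylor's formula gives
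\[
|Q(h)-Q(k)-Q(\bar h)+Q(\bar k)|\lesssim n^{\beta-0.99}|h'-k'|_2+n^\beta\|h-k\|\big(|h'|_2+|k'|_2\big).
\]
Hence
\[
[Q(h)-Q(k)]_*\lesssim n^{\beta-0.99}\big(\|h-k\|+[h-k]\big).
\]
Moreover $[E]_*=0$, and $n^{3\beta}\|E\|_*\le Cn^{-0.997}$ by Proposition \ref{error}. Send $h$ to the solution $t$ of Proposition \ref{linear} with $f=-E-Q(h)$. By \eqref{est} this map is a contraction of the ball, with constant at most $n^{-0.05}$. Its fixed point solves \eqref{eq}, and is smooth by elliptic regularity.

For fixed $n$ and $j$, we identify the manifolds for different $(\omega,a)$ equivariantly, by rescaling $z$ and sliding the surgery circles. All data then vary continuously. The fixed point lies in the interior of the ball, so it varies continuously too.

Suppose $\lambda_2=0$, and apply $B_g$ to \eqref{eq}. The Bianchi identity gives
\[
\tfrac12(\nabla_g^*\nabla_g-\Ric_g)\xi=\lambda_1B_go_1 .
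\]
Write this as $P\xi=S\xi+\lambda_1B_go_1$. The coefficients of the operator $S$ are smooth functions of the $2$-jet of $h$, and for $h=0$ it is multiplication by $E/2$. The estimates used for $Q$ give
\[
n^{3\beta}\|S\xi\|_*+n^{0.91}[S\xi]_*\le n^{-0.05}(\|\xi\|+[\xi]),\qquad
\|B_go_1\|_*+n^{0.91}[B_go_1]_*\lesssim1 .
\]
Now \eqref{gauge} follows from \eqref{est} for $1$-forms.
\end{proof}

\section{Obstruction for resolution}
Throughout this section $g=g_0+h$ and $\lambda$ are given by Proposition \ref{solve}.

\subsection{The obstruction on the Schwarzschild pieces}
\begin{proposition}\label{l2}
We have $\lambda_2>0$ if $a=n^{0.6}$, and $\lambda_2<0$ if $a=n^{0.8}$.
\end{proposition}
\begin{proof}
Write $o_S=\nabla^2\psi_3$, and pair \eqref{eq} with $\chi(20s/L)\,o_S$ in the metric $g_S$. On this region $h$ is bounded by $Cn^{-0.79}s^{-1/5}$, together with two scaled derivatives. Since $P_{g_S}o_S=0$, integration by parts bounds the contribution of $P_{g_S}h$ by
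\[
Cn^{-0.79}L^{-1/5}\cdot L^{-5}\cdot L^4\le Cn^{-1.33}.
\]
The terms $(P-P_{g_S})h+Q(h)$ are at most $C(n^{-1.2}s+n^{-0.79})n^{-0.79}s^{-2}$, and contribute $O(n^{-1.5})$.

Put $k=(1-\chi(s/3))k_1$. By \eqref{k1}, $E=d\Ric_{g_S}(k)+O(n^{-1.8})$, and the last term contributes $O(n^{-1.8}L)=O(n^{-1.35})$. The tensor $k_1$ is linear in $y$, so $d\Ric_{g_S}(k)=O(n^{-1.2}s^{-3})$. We may therefore remove the cutoff. By Green's formula,
\[
\int\langle d\Ric_{g_S}(k),o_S\rangle=\lim_{R\to\infty}\int_{s=R}\tfrac12\langle k,\partial_so_S\rangle-\tfrac12\langle\partial_sk,o_S\rangle-o_S(Bk,\partial_s).
\]
The term $A_1d\tau$ of $k_1$ is odd under $\tau\mapsto-\tau$ and contributes nothing. For $\ell_0=1$ and $k=2y_3d\tau^2$ we have $Bk=dy_3$ to leading order. By \eqref{psi} the integrand is then $-(4y_3^2/s^2+\frac12)s^{-3}$, and the limit is $-6\pi^3$. Since $\ell_0\to1$, we obtain
\[
\lambda_2\int\langle o_2,o_S\rangle=-(6\pi^3+o(1))\,b+O(n^{-1.3}).
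\]
The integral on the left is positive. By \eqref{b}, $n^{1.2}b\to-1$ for $a=n^{0.6}$, and $n^{1.2}b\to2$ for $a=n^{0.8}$.
\end{proof}

\subsection{The obstruction on the ring}
Let $\eta=\chi(r/n^{1.2})-\chi(r/n^{0.85})$, and let $\Omega\subset Z$ be its support. The region over $\Omega$ contains no Schwarzschild piece. We first evaluate the obstruction on the approximate solution.

\begin{lemma}\label{balance}
$\displaystyle\int_\Omega\langle\Ric(g_0)|_{TN},\eta o\rangle_\gamma\,d\V_\gamma=64\pi^2-4\omega^2\kappa+o(1)$.
\end{lemma}
\begin{proof}
We use the last line of \eqref{gauss}.

\textbf{Step 1: The Atiyah--Hitchin term.} On $\Omega$ the tensor $k=\gamma_N-\gamma$ is $O(1/r)$ and vanishes for $r\ge n/10$. So $\Ric(\gamma_N)=d\Ric_\gamma(k)+O(r^{-4})$ on its support, and the last term contributes $o(1)$. The adjoint of $d\Ric_\gamma$ annihilates $o$. After integration by parts, only the shell $r\asymp n^{0.85}$ remains.

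By Lemma \ref{GH}(3), the integral over that shell converges to its value on flat $\R^3\times S^1$, with $o$ replaced by $o_0$ and $k$ by $k_0=-\frac4r(dx^2-\theta^2)$. There $Bk_0=0$ and $\langle k_0,o_0\rangle=-16/r$. The limit is therefore
\[
\frac12\cdot2\pi\int_{\R^3}\Big(-\frac{16}r\Big)\,\Delta\big(\chi(r)\big)\,dx=64\pi^2 .
\]

\textbf{Step 2: The rotation term.} Replacing $K_N$ by $K$ changes the integral by $O(\omega^2n^2)$. Removing $\eta$ changes it by $O(\omega^2n^{2.6})$. So it remains to show that
\begin{equation}\label{virial}
\int_Z\langle2K^2-\Lie_YK,o\rangle=-4\kappa .
\end{equation}
By \eqref{infty}, the integrations by parts below have no boundary terms. For symmetric tensors $A_1,A_2$ and a vector field $\Xi$,
\[
\Xi\langle A_1,A_2\rangle=\langle\Lie_\Xi A_1,A_2\rangle+\langle A_1,\Lie_\Xi A_2\rangle-2\,\tr(A_1A_2\,\Lie_\Xi\gamma).
\]
Put $\mathsf c=\int\langle K^2,o\rangle$. We have $\divg X=8$, $\Lie_X\gamma=2o+4\gamma$ and $\divg Y=0$. Integrating the last identity gives
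\[
\int\langle K,\Lie_XK\rangle=2\mathsf c,\qquad-\int\langle\Lie_YK,o\rangle=\int\langle K,\Lie_Yo\rangle-4\mathsf c .
\]
Also $\Lie_Yo=\Lie_XK+\frac12\Lie_{[Y,X]}\gamma-4K$, and the middle term is orthogonal to the divergence-free tensor $K$. So the left side of \eqref{virial} equals $2\mathsf c+(2\mathsf c-4\kappa)-4\mathsf c=-4\kappa$.
\end{proof}

The tensor $o$ has size $n$ at the nuts, so pairing \eqref{eq} directly with $\eta o$ would leave errors that are too large. We use the Bianchi identity to replace $o$ by a bounded tensor.

\begin{proposition}\label{l1}
Suppose $\lambda_2=0$. Then $\lambda_1>0$ if $\omega\sqrt\kappa=2\pi$, and $\lambda_1<0$ if $\omega\sqrt\kappa=8\pi$.
\end{proposition}
\begin{proof}
Over $\Omega$, both $g_0$ and $g$ differ from $\bar g=dz^2+\gamma$ by at most $Cn^{-0.4}$, together with two scaled derivatives. So the extensions of a tensor on $Z$ which annihilate $\nu$ and $\partial_z$ agree up to a relative error of this size. Define
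\[
T=\tfrac12\Lie_{\vartheta X}\gamma-\eta o .
\]
Where $\vartheta=1$ we have $T=2\gamma$, so $T=O(\min(\sm,1))$. From \eqref{ringint} and direct integration off $\cR$,
\begin{equation}\label{ints}
\int_\Omega\min(\sm,1)(w+w^2)\rho^{-2}\lesssim n^{1+2\beta},\qquad\int_\Omega\sm w\rho^{-1}\lesssim n^{2+\beta}.
\end{equation}
The support of $\nabla\eta$ consists of two shells, with the following orders of magnitude:
\begin{equation}\label{shells}
\begin{array}{c|cccc}
&\rho&w&\sm&\text{volume}\\\hline
r\asymp n^{0.85}&n^{0.85}&n^{0.03}&1&n^{2.55}\\
r\asymp n^{1.2}&n^{1.1}&n^{-0.15}&n^{-0.4}&n^{3.4}
\end{array}
\end{equation}
For a metric $\hat g$ with Einstein tensor $\Ein_{\hat g}$, put
\begin{equation}\label{J}
J(\hat g)=-\frac1L\int\langle\Ein_{\hat g},T\rangle_{\hat g}\,d\V_{\hat g}
=\frac1L\int\big\langle\Ein_{\hat g},\tfrac12\Lie_{\vartheta X}\hat g-T\big\rangle_{\hat g}\,d\V_{\hat g}.
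\end{equation}
The two expressions agree because $\Ein_{\hat g}$ is divergence-free.

\textbf{Step 1: The value of $J(g_0)$.} The tensor $\frac12\Lie_{\vartheta X}g_0-T$ is the sum of $\eta o$ and the symmetric product of $dz$ with the $1$-form dual to $\omega[\vartheta X,Y]$. The latter is supported in $\cR$, where $\Ric(g_0)(\nu,\cdot)|_{TN}=0$ by \eqref{gauss}. So it does not contribute. The tensor $o$ is $\gamma$-trace-free, and $\gamma_N-\gamma=O(1/r)$ is supported in $\{r\le n/10\}$. By Proposition \ref{error} and Lemma \ref{balance},
\[
J(g_0)=64\pi^2-4\omega^2\kappa+o(1).
\]

\textbf{Step 2: $J(g)=J(g_0)+o(1)$.} Expand the first expression in \eqref{J}. By \eqref{ints}, the terms quadratic in $h$ are $\lesssim n^{-1.98}n^{1+2\beta}$. Replacing $g_0$ by $\bar g$ in the linear term costs $\lesssim n^{-0.4}n^{-0.99}n^{1+2\beta}$. The operator $d\Ein_{\bar g}$ is self-adjoint, and it annihilates $o$ and the Lie derivatives of $\bar g$. So what remains is
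\[
\frac1L\int\langle h,d\Ein_{\bar g}(\eta o)\rangle .
\]
The integrand is supported on the two shells and is at most $Cn^{-0.99}w\sm\rho^{-2}$. By \eqref{shells} the shells contribute $O(n^{-0.11})$ and $O(n^{-0.34})$.

\textbf{Step 3: $J(g)$ in terms of $\lambda_1$.} We have $\Ric(g)=\mu g+\lambda_1o_1-\delta_g^*\xi$. By \eqref{gauge},
\[
|\xi|\lesssim n^{3\beta}|\lambda_1|w,\qquad|\Ric(g)-\mu g|\lesssim n^{3\beta}|\lambda_1|w\rho^{-1}.
\]
By Lemma \ref{GH}(2), $|\frac12\Lie_{\vartheta X}g-T-\eta o|\le Cn^{-0.4}\sm$. The second expression in \eqref{J}, together with \eqref{ints}, now gives
\[
J(g)=\frac1L\int\langle\lambda_1o_1-\delta_{\bar g}^*\xi,\eta o\rangle_{\bar g}\,d\V_{\bar g}+O(n^{1.7}|\lambda_1|)+o(1).
\]
The last error comes from $\mu$. Since $o$ is divergence-free, the term containing $\xi$ is bounded by $L^{-1}\int|\xi||o||\nabla\eta|$. By \eqref{shells} this is $O(n^{1.8}|\lambda_1|)$. Thus
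\[
\lambda_1\Big(\int_Z\langle o_1,o\rangle+O(n^{1.8})\Big)=64\pi^2-4\omega^2\kappa+o(1).
\]
By Lemma \ref{GH}(4), each of the $n$ nuts contributes at least $cn(\log n)^{-2}$ to the integral on the left. So the bracket is positive. At the two ends of the interval, the right side tends to $48\pi^2$ and to $-192\pi^2$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{flat}}
Fix a large even $n$, and let $j\ge n^{20}$.

\textbf{Step 1: Existence.} Let $\Pi$ be the nearest-point projection of $\R^2$ onto the rectangle \eqref{param}. By Brouwer's theorem the map
\[
(\omega,a)\mapsto\Pi(\omega+\lambda_1,a+\lambda_2)
\]
has a fixed point. By Proposition \ref{l2}, $a$ is not an endpoint there, so $\lambda_2=0$. By Proposition \ref{l1}, $\omega$ is not an endpoint either, so $\lambda_1=0$. Proposition \ref{solve} gives $\Ric(g)=4\Lambda^{-2}g$. Put $M_j=M$ and $g_j=\Lambda^{-2}g$.

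\textbf{Step 2: Topology.} In $Z\cap\{r\ge r_0\}$ the fibre bounds a disc through a nut, so this space is simply connected. By van Kampen's theorem, $\pi_1(N)$ is a quotient of $\pi_1(AH)$ in which the fibre is trivial. Thus $N$ is simply connected. So is the closed manifold obtained without the surgeries, which is the union of a truncation of $N\times S^1$ with $S^3/\Gamma\times D^2$. Each surgery along a contractible circle adds an $S^3$-bundle over $S^2$ as a connected summand. Hence $M_j$ is simply connected and $b_2(M_j)\ge jq$.

\textbf{Step 3: Convergence.} As $j\to\infty$ we have $\Lambda\to\infty$. On $\{\sigma\ge\varepsilon\Lambda\}$, \eqref{eq} bounds $h$ by $C(n/(\varepsilon\Lambda))^{3/2}\to0$. So $g_j$ converges smoothly to the round metric on compact subsets of $(S^5\setminus S^1)/\Gamma$. In particular the sequence does not collapse.

Since $g\le2g_0$, for large $j$ the remaining region is covered by $C/\varepsilon$ balls of $g_j$-radius $C\varepsilon$. Any Gromov--Hausdorff limit is therefore the union of an open set locally isometric to $(S^5\setminus S^1)/\Gamma$ and a closed set of Hausdorff dimension at most $1$. In a noncollapsed Ricci limit space of dimension $m$, almost every pair of points is joined by a minimizing geodesic that avoids a given closed set of $\mathcal H^{m-1}$-measure zero \cite[Section 3]{CC}. So the limit is the metric completion of the open set, which is $S^5/\Gamma$. This proves Theorem \ref{main}.

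\textbf{Step 4: The blow-up limit.} Now let $j\to\infty$ without rescaling. Along a subsequence $(\omega,a)$ converges. By \eqref{eq} and elliptic regularity, $g$ converges to a complete Ricci-flat metric on the manifold obtained from $N\times\R$ by surgery at every $z\in L\Z$. This manifold has $b_2=\infty$, and $z\mapsto z+L$ generates a free isometric $\Z$-action.

The metric differs from the flat metric of $\R\times\R^4/\Gamma$ by $O(\sigma^{-3/2})$ as $\sigma\to\infty$, uniformly in $z$. So it has Euclidean volume growth, and the argument of Step 3 shows that its tangent cone at infinity is $\R\times\R^4/\Gamma$. If it split off a line, the other factor would be a Ricci-flat $4$-manifold with Euclidean volume growth. Such a manifold is ALE by \cite{CN,BKN}, which contradicts $b_2=\infty$. This proves Theorem \ref{flat}.\qed

\subsection{Proof of Theorem \ref{hyp}}
Keep the $z$-circle of length $jqL$. Put $\Lambda=jqL/l$ and $\mu=-4/\Lambda^2$, with $j$ so large that $\Lambda\ge n^{20}$. In Section 2.2.4 use the hyperbolic metric
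\[
d\sigma^2+\Lambda^2\sinh^2(\sigma/\Lambda)\,g_{S^3/\Gamma}+\cosh^2(\sigma/\Lambda)\,dz^2
\]
in place of the round one. For $\sigma\ge n^2$ take
\[
\rho=\Lambda\tanh(\sigma/\Lambda),\qquad w=\Big(\frac n{\Lambda\sinh(\sigma/\Lambda)}\Big)^{3/2}.
\]
The argument changes in three places.

First, $P$ is still Fredholm of index zero on symmetric $2$-tensors. By Lee's theorem \cite{Lee}, this holds on an asymptotically hyperbolic $5$-manifold for H\"older spaces with any exponential decay rate in $(0,4)$, and our rate is $3/2$.

Second, Step 5 of Proposition \ref{linear} follows from the maximum principle alone. In units where $\Lambda=1$, the hyperbolic metric has $\langle\mathring Rt,t\rangle\le|t|^2$. So $(\Delta+2)|t|\ge-2|f|$ for both kinds of tensors, while
\[
(\Delta+2)(\sinh\sigma)^{-p}=\big((p^2-2p)\coth^2\sigma+2-2p\big)(\sinh\sigma)^{-p}.
\]
Thus $p=3/2$ gives a barrier comparable to $w$ on all of $\{r\ge An\}$. The supersolution with $p=1$ decays more slowly, which justifies the comparison at infinity.

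Third, the norm $\|\xi\|$ in Proposition \ref{solve} is finite, by interior estimates for \eqref{eq} on the hyperbolic end.

Propositions \ref{l2} and \ref{l1} are unchanged. Steps 1--3 above then give complete Einstein metrics $g_j=\Lambda^{-2}g$ with $\Ric(g_j)=-4g_j$ and $b_2\geq jq$, converging to $\mathbb H^5/(\Z\times\Gamma)$. On the end, again in units where $\Lambda=1$, we have $Ph=-Q(h)=O(e^{-3\sigma})$. The function $e^{-3\sigma}$ is a strict supersolution of $\Delta+2$ near infinity, so $h=O(e^{-3\sigma})$. Hence $g_j$ has a $C^2$ conformal compactification, with conformal infinity $(\R/l\Z)\times S^3/\Gamma$.\qed

\end{document}
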